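\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hmargin=3cm,vmargin=3cm]{geometry}
\usepackage{parskip}
\newtheorem{thm}{Theorem}
\newtheorem{lma}{Lemma}
\newtheorem{cor}{Corollary}
\theoremstyle{remark}
\newtheorem*{rmk}{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\Gb}{\overline{\mathcal{G}}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\om}{\omega}
\newcommand{\eps}{\varepsilon}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\Cal}{Cal}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\len}{len}
\DeclareMathOperator{\vol}{vol}

\begin{document}

\title{\textbf{On the large-scale geometry of the $L^p$-metric on Hamiltonian groups in dimension four and higher}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
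We prove that the group of compactly supported Hamiltonian diffeomorphisms of a ball of dimension at least four, with the hydrodynamic $L^2$-metric, is quasi-isometric to Hilbert space. This follows from a formula that computes the $L^p$-metric, $1<p\le 2$, up to multiplicative and additive constants, on the Hamiltonian group of every compact symplectic manifold of dimension at least four.
\end{abstract}

\tableofcontents

\section{Introduction and main results}

\subsection{Introduction}

Shnirel'man \cite{Sh} discovered that the volume-preserving diffeomorphisms of the three-dimensional cube form a bounded set in the hydrodynamic $L^2$-metric. Eliashberg and Ratiu \cite{ER} showed that symplectomorphisms behave differently. The Hamiltonian group of a ball, or of any compact exact symplectic manifold, has infinite $L^p$-diameter, and so does the kernel of the Calabi homomorphism. This raises the problem of describing these unbounded spaces at large scale.

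Most later work concerns surfaces, where trajectories form braids \cite{GL,GG}. Benaim and Gambaudo \cite{BG} found undistorted free and free abelian subgroups for the disc. Brandenbursky and Shelukhin found flats of every dimension for the sphere, first for $p>2$ \cite{BS1} and then for all $p$ \cite{BS2}; see \cite{BMS} for general surfaces. In higher dimensions, Brandenbursky \cite{Br} and Brandenbursky and K\k{e}dra \cite{BK} obtained quasi-isometric embeddings from the fundamental group. These results rest on lower bounds for the metric, matched by upper bounds on special subgroups. To our knowledge, the quasi-isometry type of an unbounded Hamiltonian group with an $L^p$-metric has not been determined in any example.

In this paper we prove a matching upper bound on the whole group, for every compact symplectic manifold of dimension at least four and $1<p\le2$. Three quantities turn out to control the metric: how far the particles travel in the universal cover, their symplectic actions, and finitely many averaged areas. For the ball only the action remains, and it identifies the group with $L^p$ up to quasi-isometry.

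Approximating a diffeomorphism in measure by a short flow that permutes small cubes is a classical technique \cite{Ka,Sh}. The difficulty is the remainder, which is trivial on most of the manifold but arbitrarily complicated on the rest. We do not estimate it directly. We show that in the limit such remainders are central in the completion of the group, and then that the resulting central extension has trivial kernel. The geometric input is that sets of codimension two have zero $p$-capacity for $p\le 2$, and that their complements are symplectically flexible. Flexibility of this kind appears in \cite{Bi,SSVZ}, and one of our steps is a variant of symplectic folding \cite{LM}. To pass from a cube to a manifold we use a theorem of Rowen, Teicher and Vishne \cite{RTV} on transpositions along a graph.

\subsection{Preliminaries}

\subsubsection{The $L^p$-metric}

Let $(M,\om)$ be a compact connected symplectic manifold of dimension $2n$, possibly with boundary. Fix a Riemannian metric, let $\mu$ be the normalized symplectic volume, and write $|\cdot|_p$ for the norm of $L^p(\mu)$. Hamiltonians have compact support in the interior of $M$, and $\iota_{X_H}\om=dH$. Their time-one maps form the group $\G$. Set
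\[
l_p(H)=\int_0^1|X_{H_t}|_p\,dt,\qquad \|\phi\|_p=\inf\{l_p(H): H\text{ generates }\phi\},\qquad d_p(\phi,\psi)=\|\phi\psi^{-1}\|_p .
\]
Since $\|f\phi f^{-1}\|_p\le \mathrm{Lip}(f)\|\phi\|_p$, this makes $\G$ a topological group. Its two-sided completion $\Gb$ is a Polish group, to which the norm extends. Flows with disjoint supports can be run simultaneously at constant speeds, so their time-one maps satisfy
\begin{equation}\label{parallel}
\Big\|\prod_i\phi_{H_i}\Big\|_p^p\le\sum_i l_p(H_i)^p .
\end{equation}
For a $2$-form $\sigma$ define $\tr\sigma$ by $n\,\sigma\wedge\om^{n-1}=(\tr\sigma)\,\om^n$. By Stokes' theorem, every $1$-form $\beta$ satisfies
\begin{equation}\label{stokes}
\int_M\beta(X_H)\,d\mu=\int_M H\tr(d\beta)\,d\mu .
\end{equation}
The letter $C$ denotes constants that may change from line to line.

\subsubsection{The action}

Suppose that $\om=d\lambda$. The \emph{action} of $\phi\in\G$ is
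\[
a_\phi=\int_0^1\big(\lambda(X_{H_t})+H_t\big)\circ\phi_t\,dt .
\]
It is the primitive of $\phi^*\lambda-\lambda$ that vanishes near $\partial M$. We normalize the Calabi homomorphism as $\Cal(\phi)=\int a_\phi\,d\mu$.

Let $\E(M)$ be the group of pairs $(T,a)$, where $T$ is a measure-preserving bijection of $M$ modulo null sets and $a\in L^p(M)$, with product $(T,a)(S,b)=(TS,\,a\circ S+b)$. The norm
\[
\Delta(T,a)=|\mathrm{dist}(T,\id)|_p+|a|_p
\]
makes it a Polish group. We regard $\G$ as a subgroup via $\phi\mapsto(\phi,a_\phi)$. The Minkowski and Poincar\'e inequalities give
\begin{equation}\label{ER}
\Delta(\phi)\le C\|\phi\|_p ,
\end{equation}
which is in essence the estimate of \cite{ER}. We call $[a]=(\id,a)$ a \emph{shift}.

\subsubsection{Shortcuts}

Now let $M$ be arbitrary, and fix closed $2$-forms $\sigma_1,\dots,\sigma_m$ representing a basis of $H^2(M;\R)$. We write $\sigma(u)$ for the integral of a form $\sigma$ over a chain $u$.

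Let $H$ generate $\{\phi_t\}$, and let $P_x$ be the trajectory of $x$. A \emph{shortcut} for $H$ consists of paths $\gamma_x$ from $x$ to $\phi_1(x)$ and homotopies $u_x$ with fixed endpoints between $\gamma_x$ and $P_x$, oriented so that $\partial u_x=P_x-\gamma_x$. We require them to be uniformly Lipschitz maps depending measurably on $x$. Put
\[
b(x)=\om(u_x)+\int_0^1H_t(\phi_tx)\,dt,\qquad
\kappa_j=\int_M\sigma_j(u_x)\,d\mu-\int_0^1\!\!\int_M H_t\tr\sigma_j\,d\mu\,dt .
\]
The \emph{cost} of the shortcut is
\[
|\len\gamma|_p+|b|_p+\sum_j|\kappa_j| .
\]
Let $\Lambda_p(\phi)$ be the infimum of the costs of shortcuts for Hamiltonians generating $\phi$.

The paths $\gamma_x$ are subject to no continuity in $x$, disjointness or incompressibility. Moreover, it suffices to consider one Hamiltonian in each homotopy class of paths to $\phi$, up to an additive constant if $M$ is closed (Appendix \ref{App:homotopy}).

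\subsection{Main results}

Throughout, $2n\ge4$ and $1<p\le2$. Our first theorem is the distance formula.

\begin{thm}\label{main}
For every compact connected symplectic manifold of dimension at least four there is a constant $C$ such that for all $\phi\in\G$
\[
C^{-1}\Lambda_p(\phi)\le\|\phi\|_p\le C\,(\Lambda_p(\phi)+1).
\]
\end{thm}

It rests on a description of the completion in the case of a cube.

\begin{thm}\label{local}
For the cube $Q=(0,1)^{2n}$, the inclusion $\G\to\E(Q)$ extends to an isomorphism of topological groups $\Gb\cong\E(Q)$. Moreover $\|(T,a)\|_p\le C(1+|a|_p)$.
\end{thm}

In the setting of Eliashberg and Ratiu the formula takes a simple form.

\begin{cor}\label{Hilbert}
Let $M$ be exact and simply connected, for example a ball. Then $\phi\mapsto a_\phi$ has dense image in $L^p(M)$, and
\[
C^{-1}|a_\phi-a_\psi|_p\le d_p(\phi,\psi)\le C\,(|a_\phi-a_\psi|_p+1).
\]
In particular, $\G$ with the $L^2$-metric is quasi-isometric to Hilbert space.
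\end{cor}

\begin{cor}\label{consequences}
Let $M$ be exact and simply connected.
\begin{enumerate}
\item No non-abelian free group embeds quasi-isometrically in $(\G,d_p)$, even as a metric space.
\item The spaces $(\G,d_p)$, $1<p\le2$, are pairwise not quasi-isometric.
\item Every homogeneous quasimorphism on $\G$ bounded by $C(1+\|\cdot\|_p)$ is a multiple of $\Cal$.
\item The growth rate $\lim\|\phi^k\|_p/k$ is comparable to $|\bar a_\phi|_p$, where $\bar a_\phi$ is the Birkhoff average of $a_\phi$.
\end{enumerate}
\end{cor}

Statements 1 and 3 are false for the two-dimensional disc \cite{BG,Br}. Some restriction on $p$ is also needed, since Corollary \ref{Hilbert} fails for the ball when $p>2n$ (Section \ref{Sec:exact}). We do not treat $p=1$ or $2<p\le2n$.

\section{Proof}\label{Sec:proof}

For the lower bound in Theorem \ref{main}, take $\gamma_x=P_x$ and the constant homotopy, with $H_t$ of zero mean if $M$ is closed. The cost is at most $Cl_p(H)$, by the Minkowski and Poincar\'e inequalities.

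The upper bound is deduced from Theorem \ref{local} in Section \ref{Sec:top}. Here we reduce Theorem \ref{local} to analytical bounds, which are proved in Section \ref{Sec:an}. In this section and that one, $\G$ and $\E$ are the groups of the cube $Q$.

A \emph{dyadic permutation} permutes the dyadic cubes of some size by translations. Let $\D\subset\E$ consist of the pairs $(T,a)$ where $T$ is such a permutation and $da=T^*\lambda-\lambda$ on each cube. The pairs defined on a given partition into $N$ cubes form a group $\R^N\rtimes S_N$, in which $S_N$ consists of the pairs whose action vanishes at the centers. The group $\D$ is dense in $\E$ by the weak approximation theorem \cite{Ha}. Permutations become even after subdivision, so $[\D,\D]$ is the subgroup $\D_0$ of pairs with $\int a=0$.

We say that $g_k\to g$ \emph{sharply} if $g_k\to g$ in $\E$ and the pairs $g_k$ and $g$ coincide on open sets whose measures tend to $1$. For $g\in\D\cup\G$, let $\nu(g)$ be the infimum of $\limsup\|\psi_k\|_p$ over sequences $\psi_k\in\G$ converging sharply to $g$.

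\begin{lma}\label{swap}
Let $T$ exchange by translation the two halves of a rectangular box $[0,2\alpha]\times P$, where the first factor is any coordinate axis. There are Hamiltonian flows supported inside the box, with velocity at most $C\alpha$, whose time-one maps agree with $T$ on open sets of nearly full measure, and whose actions converge in $L^p$ to the integral of $\lambda$ along the segment from $q$ to $T(q)$.
\end{lma}

\begin{lma}\label{nu}
For $g\in\D\cup\G$ we have $\nu(g)\le C(1+\Delta(g))$, and $\nu(g)\to0$ as $\Delta(g)\to0$.
\end{lma}

\begin{lma}\label{comm}
For fixed $h\in\G$ and variable $s\in\G$, we have $\|[s,h]\|_p\to0$ as $\Delta(s)\to0$.
\end{lma}

We also need two combinatorial facts. For dyadic side lengths $\rho'<\rho$, let $P(\rho,\rho')$ be a union of dyadic $\rho'$-cubes, one in each dyadic $\rho$-cube.

\begin{lma}\label{comb}
(a) There is $k$, independent of $N$, such that each $f\in\R^N$ with zero sum can be written as $f_1+\dots+f_k$, where $|f_j|_p\le C|f|_p$ and $f_j\circ T_j=-f_j$ for some involutions $T_j\in S_N$.

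(b) Given $\rho,\rho'$, every dyadic permutation $T$ with $|T-\id|_p$ small enough is a product $T_1T_2T_3$ of dyadic permutations, where $T_1,T_3$ preserve each $\rho$-cube and $T_2$ is supported in $P(\rho,\rho')$.
\end{lma}

\begin{proof}
(a) Take a bounded-degree expander on $N$ vertices, and split its edges into $k$ matchings $T_j$. On functions with zero sum, the Markov operator $A=\frac1{2k}\sum(1+T_j)$ has $\ell^2$-norm bounded away from $1$. By interpolation with $\ell^1$, its powers decay exponentially in $\ell^p$ on such functions, uniformly in $N$. So $f=(1-A)b$ with $|b|_p\le C|f|_p$. Put $f_j=(b-b\circ T_j)/2k$.

(b) The set of points that change $\rho$-cube has small measure. Let $T_3$ move them into $P(\rho,\rho')$ within their $\rho$-cubes. Each $\rho$-cube loses as much volume as it receives, so a permutation $T_2$ of these points takes each to its target $\rho$-cube.
\end{proof}

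\begin{proof}[Proof of Theorem \ref{local}]
\emph{Step 1: a central extension.} By \eqref{ER} the inclusion extends to a continuous homomorphism $\pi:\Gb\to\E$. By Lemma \ref{nu} its image is dense, and the image of every non-empty open set is somewhere dense. Hence closed nowhere dense sets have nowhere dense preimages, and $\pi(\Gb)$ is not meagre. Being an analytic subgroup, it is open by Pettis' theorem \cite[9.9]{Ke}. So $\pi$ is onto, and a continuous epimorphism of Polish groups is open.

By Lemma \ref{comm}, $K=\ker\pi$ is central. Thus the commutator $c(g,g')\in\Gb$ of lifts of $g,g'\in\E$ is well defined. It is jointly continuous because $\pi$ is open.

\emph{Step 2: relations.} We claim that $\prod[g_i,g_i']=1$ in $\D$ implies $\prod c(g_i,g_i')=1$. By Hopf's formula, this says that the homomorphism $H_2(\R^N\rtimes S_N;\Z)\to K$ defined by the extension vanishes. As $H_1(S_N;\R^N)=0$, its domain is generated by the images of $H_2(\R^N)$ and $H_2(S_N)$. These groups are generated by the classes of commuting pairs: pairs of shifts in the first case, and the pair $(12),(34)$ in the second.

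On shifts, $c$ is biadditive, alternating, continuous and $S_N$-invariant. For basis vectors $e_i,e_j$ and real $t$, invariance under $(ij)$ gives $c(te_i,te_j)^2=1$. Hence $c(te_i,te_j)=c(\frac t2e_i,\frac t2e_j)^4=1$. So $c$ is trivial on rational vectors, and then on all vectors.

The map $g\mapsto c((12),g)$ is a homomorphism from the group of elements of $\D$ supported in cubes $3$ and $4$ to the abelian group $K$. After subdivision, $(34)$ lies in the commutator subgroup of that group. So $c((12),(34))=1$, which proves the claim.

We obtain a homomorphism $J:\D_0\to\Gb$ with $J([g,g'])=c(g,g')$.

\emph{Step 3: $J$ is continuous.} Given $\eps$, it suffices to write every $g=(T,a)\in\D_0$ with $\Delta(g)$ small enough as a product of at most $2k+3$ commutators of elements of $\D$ with $\Delta<\eps$. Choose $\rho$ small and then $\rho'\ll\rho$, and put $P=P(\rho,\rho')$. On a fine enough partition, every element of $S_N$ that preserves the $\rho$-cubes, or is supported in $P$, has $\Delta<\eps$.

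Apply Lemma \ref{comb}(b) and subdivide. Then $g=T_1T_2T_3[f]$, with $T_i\in S_N$, and with $f$ of zero sum and small $L^p$-norm. An even permutation is a commutator, so each $T_i$ is a commutator of permutations of its own type. Let $f'$ be supported in $P$, constant on each of its cubes, and have the same integral as $f$ over each $\rho$-cube. Apply Lemma \ref{comb}(a) to $f'$ on $P$, and to $f-f'$ in all the $\rho$-cubes simultaneously. Each resulting shift $[f_j]$ is the commutator of the corresponding involution with $[-f_j/2]$.

\emph{Step 4.} The map $J$ extends continuously to $\{(T,a):\int a=0\}$, and $J([g,g'])=c(g,g')$ for all $g,g'\in\E$. Thus $J\pi(\phi)=\phi$ on $[\G,\G]$, which equals $\ker\Cal$ by Banyaga's theorem \cite{Ba}.

Choose a flow $f^t$ with $\Cal(f^t)=t$. If $\Delta(\phi_i)\to0$, then $t_i=\Cal(\phi_i)\to0$, and $\phi_if^{-t_i}=J\pi(\phi_if^{-t_i})\to\id$ in $\Gb$. So $\Delta$ and $\|\cdot\|_p$ define the same topology on $\G$, and $\pi$ is an isomorphism. It follows that $\|g\|_p\le\nu(g)$ on $\D$. Lemma \ref{nu} and density give the stated bound.
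\end{proof}

\section{Topological bound}\label{Sec:top}

In this section we prove the upper bound in Theorem \ref{main}.

\subsection{Local elements}

A \emph{box} is an open subset of the interior of $M$ identified with $Q$ by a chart that multiplies the symplectic form by a constant and extends to an embedding of $\overline Q$. Every point has arbitrarily small neighborhoods that meet the interior in a box. At a boundary point, use Darboux coordinates in which $\partial M$ is a coordinate hyperplane.

By Theorem \ref{local}, each box $B$ gives a continuous homomorphism $\E(B)\to\Gb$. By density, these homomorphisms are compatible with inclusions, and disjoint boxes have commuting images. Fix a finite cover by such neighborhoods, so fine that any two of its boxes that meet lie in a larger box. Call a set \emph{small} if its diameter is less than a Lebesgue number of the cover.

Suppose that a transformation $T$, paths from $x$ to $T(x)$, and a function $b$ are all carried by a small set. They define a \emph{local element} $(T,a)$ of $\Gb$, where $a$ is $b$ plus the integral of a local primitive of $\om$ along the path. It does not depend on the box. Products of local shifts define $[b]\in\Gb$ for all $b\in L^p(M)$. These elements commute, a local element conjugates $[b]$ to $[b\circ T^{-1}]$, and
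\begin{equation}\label{shiftbound}
\|[b]\|_p\le C(1+|b|_p).
\end{equation}

\subsection{Moving cells along a graph}

Fix a smooth triangulation of $M$ with mesh much smaller than the Lebesgue number. Let $\Gamma$ be its $1$-skeleton. A spanning tree identifies $\pi_1(\Gamma)$ with a free group $F$ on generators $e_1,\dots,e_t$. Let $\Gamma^+$ be $\Gamma$ with $t+5$ short leaves added.

Choose disjoint small symplectic discs in the interior of $M$ near the vertices of $\Gamma^+$, and join them by disjoint symplectic bands near the edges. The resulting surface $\Sigma$ has trivial symplectic normal bundle, so it has a product neighborhood $\Sigma\times A$, with $A\subset\R^{2n-2}$ a small cube. In each disc fix an area-preserving copy of a tiny square $S$. For each edge, the two copies at its ends are the outer squares of a row of three squares, embedded in $\Sigma$ near that edge with area preserved. Indeed, one can embed a row anywhere in the band and then move its outer squares into place.

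We call the copies of $\Omega=S\times A$ \emph{sites}. Choosing $\vol\Omega$ small and dividing $\vol M$, partition $M$ into more than $2t$ \emph{pieces} of volume $\vol\Omega$ and of diameter at most a few times the mesh, with the sites among them. Identify each remaining piece with $\Omega$ as a measure space. A dyadic partition of $\Omega$ then divides $M$ into $N$ \emph{cells}, identified with one another. We refine it whenever convenient. Assign to each piece a nearby vertex of $\Gamma$, the evident one for a site. Choose measurably short paths $\ell_x$ from each point $x$ to its vertex $v(x)$.

Let $\W$ be the group whose elements $w$ consist of a permutation $T$ of the cells and edge paths $w_i$ in $\Gamma$ from $v(i)$ to $v(Ti)$, up to backtracking, such that $\sum_iw_i=0$ as a $1$-chain. We use the main theorem of \cite{RTV} in the following form.

\begin{quote}
Put a token on each vertex of a connected simple graph with at least five vertices. Consider the group of families of edge paths, up to backtracking, that permute the tokens and have zero sum. It is generated by the exchanges along the edges. Defining relations are $u^2=1$; $uv=vu$ for disjoint edges; $uvu=vuv$ for adjacent edges; and $[u,vwv]=1$ for three edges at a vertex.
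\end{quote}

To apply this to $\W$, place one cell at each vertex of $\Gamma$ and attach every other cell $i$ as a leaf at $v(i)$. Send each exchange $w$ to the local element with paths $\ell_x\,w_x\,\ell_{Tx}^{-1}$ and $b=0$. Each defining relation either takes place in one box, where it holds because backtracking contributes no action, or concerns two disjoint boxes. We obtain a homomorphism
\[
\Psi:\W\to\Gb .
\]
By the same theorem applied to a subgraph, if $w$ is carried by a small connected subgraph, then $\Psi(w)$ is the local element with paths $\ell_xw_x\ell_{Tx}^{-1}$ and $b=0$. In particular, $\Psi$ is compatible with refinement.

\begin{lma}\label{length}
$\|\Psi(w)\|_p\le C(1+|\len w|_p)$, with $C$ independent of $N$.
\end{lma}

\begin{proof}
Any permutation of the cells, with paths in the spanning tree, is a bounded product of permutations supported in two neighboring pieces: fill the pieces one at a time, starting at the leaves. Its image therefore has bounded norm. So we may assume that $T=\id$ and $w\in F^N$, and we may rearrange cells freely.

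Let $P_0,\dots,P_t$ be distinct pieces, and let $f:\Omega\to F$ be constant on cells. Let $k(f)\in\W$ equal $f$ on $P_0$ and $e_j^{-m_j(f)}$ on $P_j$, where $m_j$ is the exponent sum of $e_j$. We first prove the lemma for $k(f)$. After rearrangement, the $P_j$ are sites and $f$ is constant on each $S\times A'$, where $A'$ runs over a dyadic partition of $A$.

Apply Lemma \ref{swap} three times in a row of squares. This exchanges the copies of $S\times A'$ in adjacent sites, as a limit in $\Gb$ of flows in $\Sigma\times A'$ of length at most $C(\vol A')^{1/p}$. The limit differs from the $\Psi$-image of the exchange by a bounded shift on the exchanged sets. By the theorem above for $\Gamma^+$, the part of $k(f)$ over $A'$ is a product of at most $C\len f$ such exchanges. The sets $\Sigma\times A'$ are disjoint, so \eqref{parallel} and \eqref{shiftbound} give the required bound.

For general $w$, choose disjoint sets $R,R'$ of $t$ pieces each. Use elements $k(f)$ with $P_1,\dots,P_t$ in $R$ to cancel $w$ on each piece outside $R$. Then use $R'$ to cancel what lies on $R$. This takes boundedly many factors, all of length at most $C|\len w|_p$ in $L^p$. On the $j$-th piece of $R'$ there remains $e_j^{m}$, where $m$ is an integer function with zero sum and $|m|_p\le C|\len w|_p$.

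If $m$ is odd under an involution of the cells, then $e_j^m$ is a rearrangement of some $k(f)$. In general, apply Lemma \ref{comb}(a) to $m$ and round the summands towards zero. The error is a bounded integer function with zero sum. Pair its positive units with its negative units, and split the resulting bounded-degree multigraph into matchings. This writes the error as a bounded sum of odd functions as well.
\end{proof}

A \emph{lasso} is an edge loop that follows a path, goes around one triangle, and returns along the path. A \emph{filling} of an edge loop is the integral $2$-chain given by an expression of the loop as a product of lassos. By cellular approximation, each null-homotopy gives a filling with the same integrals of closed $2$-forms.

\begin{lma}\label{filling}
Let $r\in\W$ fix the cells, and suppose that its loops $r_i$ have fillings $c_i$ with $\sum c_i=0$. Then $\Psi(r)=[\om(c)]$, where $\om(c)$ equals $\om(c_i)$ on cell $i$.
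\end{lma}

\begin{proof}
Both sides are multiplicative in $(r,c)$. If two cells at a vertex of a triangle go around it in opposite directions, the identity holds in a box. Conjugating in $\W$, we get it for any two cells following any two opposite lassos around the same triangle. The conjugating element exists because a third cell can absorb the sum of the paths.

Such pairs generate all $(r,c)$. Choose disjoint sets $R,R'$ of cells, each indexed by the triangles, and fix for each of these cells a lasso around its triangle. Cancel the lassos of the cells outside $R$ against the fixed lassos in $R$. Then cancel those in $R$ against $R'$. Each cell of $R'$ is left with a power of its own lasso, and the exponents vanish because $\sum c_i=0$.
\end{proof}

\subsection{Proof of the upper bound}

Let $H$ generate $\phi$ and have a shortcut of cost $D$.

\emph{Step 1: fragmentation.} Take a partition of unity $\chi_j$ with supports smaller than the mesh, and $1$-periodic functions $\theta_j\ge0$ of mean $1$ with disjoint supports. By averaging, the flows of $\sum_j\theta_j(kt)\chi_jH_t$ converge to $\phi_t$ in $C^\infty(M)$, uniformly in $t$, as $k\to\infty$. Their time-one maps converge in $d_p$, since the endpoint of a Hamiltonian isotopy $C^\infty$-close to the identity has a small generating function. Adding thin strips to the homotopies gives shortcuts whose costs tend to $D$. So we may assume that $\phi=f_L\cdots f_1$, and that $H$ is the concatenation of Hamiltonians $H^l$ generating $f_l$, each with support smaller than the mesh.

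\emph{Step 2: discretization.} Let $B_l$ be a box containing a neighborhood of the pieces that meet the support of $H^l$, together with a small tree joining their vertices. Approximate $(f_l,a_{f_l})$ in $\E(B_l)$ by $g_l=(T_l,a_{f_l})$, where $T_l$ permutes the cells of these pieces. Then $g_l=\Psi(w^l)[b_l]$, with $w^l$ carried by that tree. The product
\[
g=g_L\cdots g_1=\Psi(w)[b^*]
\]
tends to $\phi$ in $\Gb$ as the approximations improve. Below, $o(1)$ refers to this limit.

Let $P'_x$ be the concatenation of the $L$ local paths of $x$ under $g$. Up to backtracking it is $\ell_xw_x\ell_{Tx}^{-1}$. Both $\len P'_x$ and $b^*$ stay bounded in the limit. Outside a set of measure $o(1)$, the $l$-th portions $P_{x,l}$ of $P_x$ and $P'_{x,l}$ of $P'_x$ have endpoints at distance $o(1)$. Joining them by homotopies in $B_l$, we get a homotopy $h_x$ with $\partial h_x=P_x-P'_x$, up to a segment of length $o(1)$.

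If $\sigma$ is closed and $\sigma=d\beta_l$ on $B_l$, then
\[
\sigma(h_x)=\sum_l\big(\beta_l(P_{x,l})-\beta_l(P'_{x,l})\big)+o(1).
\]
Take $\sigma=\om$. Since $f_l$ and $g_l$ have the same action,
\[
b^*(x)=\om(h_x)+\int_0^1H_t(\phi_tx)\,dt+o(1).
\]
For any $\sigma$, the mean of $\beta_l(P'_{x,l})$ is zero, because $\sum_iw^l_i=0$ and $T_l$ preserves $\mu$. Hence \eqref{stokes} gives
\[
\int\sigma(h_x)\,d\mu=\int_0^1\!\!\int H_t\tr\sigma\,d\mu\,dt+o(1).
\]
Put $u'_x=u_x-h_x$. This is a homotopy with boundary $P'_x-\gamma'_x$, where $\gamma'_x$ is a slight extension of $\gamma_x$. On the exceptional set take $\gamma'_x=P'_x$ and the constant homotopy. Then
\begin{equation}\label{discrete}
|\len\gamma'|_p+|\om(u')+b^*|_p+\sum_j\Big|\int\sigma_j(u'_x)\,d\mu\Big|\le D+o(1).
\end{equation}
Fix $g$ for which this error and $d_p(g,\phi)$ are at most $1$.

\emph{Step 3: balancing.} Replace $\ell_x^{-1}\gamma'_x\ell_{Tx}$ by an edge path $\bar w_x$, with both its length and the area swept at most $C(1+\len\gamma'_x)$. Then $u'_x$ yields a filling $c_x$ of the loop $w_x\bar w_x^{-1}$. The data are uniformly Lipschitz, so $(\bar w_x,c_x)$ can be chosen measurably with finitely many values. Refine the cells and use the most frequent value on each. By \eqref{discrete},
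\begin{equation}\label{cellular}
|\len\bar w|_p+|\om(c)+b^*|_p+\frac1N\sum_j\Big|\sigma_j\Big(\sum_ic_i\Big)\Big|\le C(D+1).
\end{equation}
Also $\partial\sum c_i=-\sum\bar w_i$ has norm at most $CN(D+1)$.

On real $2$-chains, the kernel of $c\mapsto(\partial c,\sigma_1(c),\dots,\sigma_m(c))$ is the space of boundaries. So $\sum c_i$ is an integral boundary plus a sum of at most $CN(D+1)$ oriented triangles. The boundary of a $3$-simplex is a sphere of zero symplectic area, so we may subtract the first term from one of the $c_i$. We cancel the second by appending at most $C(D+1)$ lassos to each $\bar w_i$. Now $\sum c_i=0$, and \eqref{cellular} still holds with a larger constant.

It follows that $\sum\bar w_i=0$, so $\bar w\in\W$. By Lemma \ref{filling},
\[
g=\Psi(\bar w)\,[\om(c)+b^*].
\]
Lemma \ref{length} and \eqref{shiftbound} give $\|g\|_p\le C(D+1)$. This proves Theorem \ref{main}. \qed

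\section{Analytical bounds}\label{Sec:an}

\subsection{Permuting cubes}

\begin{proof}[Proof of Lemma \ref{swap}]
Let $x$ be the first coordinate, $y$ its conjugate, and $z$ the rest. Cut the $(x,y)$-face into rectangles $R$ of size $2\alpha\times\delta$. For $q\in R$, let $I(q)$ be the area of the concentric dilate of $R$ whose boundary contains $q$. The Hamiltonian $(\mathrm{area}\,R-I)/2$ has period $2$, and its time-one map is the central symmetry. Apply it to each $R$ and then to both halves of $R$. The result is $T$.

Rounding the corners, and smoothing near the centers and boundaries, spoils an arbitrarily small proportion of the points. The Hamiltonians are $O(\alpha\delta)$, with gradient $O(\alpha)$. Multiply them by a cut-off in $z$, and take $\delta$ much smaller than its transition width. The actions are bounded. The unspoiled trajectories stay within $\delta$ of a line parallel to the $x$-axis, which gives the stated limit.
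\end{proof}

\begin{proof}[Proof of Lemma \ref{nu}]
The function $\nu$ is symmetric, subadditive, and lower semicontinuous under sharp convergence. A homothety of ratio $\rho$ multiplies lengths by $\rho^{1+2n/p}$ and shifts by $\rho^2$. We use this and \eqref{parallel} repeatedly.

\emph{Step 1: permutations.} For a dyadic permutation $T$, define $\nu(T)$ as before, but with no condition on actions. Label the cubes by the binary digits of their coordinates. By the Bene\v{s} network \cite{Be}, $T$ is a product of permutations each of which changes only one digit, with each digit used at most twice.

Consider a factor that changes the $j$-th digit of $x$ on a dyadic set $P$. Take a digit of $y$ finer than the $j$-th and than the partition. Let $\sigma$ change the $j$-th digit of $x$ wherever this fine digit is $0$, and let $u$ change the fine digit on $P$. The factor equals $\sigma u\sigma u$. Both $\sigma$ and $u$ are disjoint unions of exchanges as in Lemma \ref{swap}, with $\alpha\le2^{-j}$. Hence $\nu(T)\le C\sum_j2^{-j}\le C$.

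By scaling, $\nu(T)\le C\rho$ if $T$ preserves the $\rho$-cubes. A transposition of $\rho'$-cubes is a product of $C/\rho'$ adjacent ones, so it has $\nu\le C\rho'^{\,2n/p}$. At most $\rho^{-2n}$ transpositions gather $P(\rho,\rho')$ into one cube of side $\rho'/\rho$. So permutations supported in $P(\rho,\rho')$ have $\nu\to0$ as $\rho'\to0$. By Lemma \ref{comb}(b), $\nu(T)\to0$ as $|T-\id|_p\to0$.

\emph{Step 2: bounded shifts.} Let $a$ be constant on dyadic cubes. By conjugation and Step 1, rearranging $a$ changes $\nu[a]$ by at most $C$.

Let $I_j$ be the function $I$ above for the unit square in the $j$-th symplectic plane. Where $I_j$ is the largest, the Hamiltonian $1-\max_jI_j$ makes one full turn in that plane. Its time-one map is the identity there, with action $1$. Round the squares, smooth near the singular set and cut off near the boundary, keeping the gradient bounded. This gives $\nu[1]\le C$.

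By scaling and iteration, the indicator of a dyadic cube of side $\rho$ has $\nu\le C\rho^{2n/p-1}$. Any dyadic set $P$ can be rearranged into a union of dyadic cubes, fewer than $2^{2n}$ of each size. As $p<2n$, we get $\nu[1_P]\le C$. Applying this in each cube of side $2^{-j}$ gives $\nu[4^{-j}1_P]\le C2^{-j}$.

Now expand $a$ in base $4$. A far enough tail is realized, at arbitrarily small length, by a Hamiltonian equal to it on most of each cube of the fixed partition. Thus $\nu[a]\le C(1+\sup|a|)$.

\emph{Step 3: general shifts.} Number the four quarters of the first unit square cyclically, and let $A'$ be a dyadic cube in the other coordinates $z$. Over $A'$, perform the exchanges $(12)$, $(23)$, $(34)$, $(23)$, $(12)$, $(14)$. Their product is the identity. The limiting action is $\frac14$ on one quarter, $-\frac14$ on another, and zero elsewhere. The length is at most $C(\vol A')^{1/p}$.

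Repeating this $m(z)$ times, and correcting the error by Step 2, we realize the shift $\pm m(z)/4$ on these two quarters with $\nu\le C(1+|m|_p)$. By Lemma \ref{comb}(a), the function $a$ is the sum of its mean, a function bounded by $C$, and boundedly many rearranged shifts of this kind with $|m|_p\le C|a|_p$. Hence $\nu[a]\le C(1+|a|_p)$. Applying this in each $\rho$-cube gives $\nu[a]\le C(\rho+|a|_p/\rho)$.

\emph{Step 4: the group $\D$.} Given $(T,a)\in\D$, choose $\psi$ that agrees with $T$ on a large open set and has norm nearly $\nu(T)$. On that set $a-a_\psi$ is locally constant. Approximate it by a function constant on dyadic cubes, and compose $\psi$ with a realization of this shift. By \eqref{ER},
\[
\nu(T,a)\le\nu(T)+C\rho+C\,(|a|_p+\nu(T))/\rho
\]
for every dyadic $\rho\le1$. This proves both assertions on $\D$.

\emph{Step 5: the group $\G$.} Call a diffeomorphism negligible if we can generate it by a Hamiltonian with arbitrarily small $C^1$-norm. Given $s\in\G$, it suffices to find a negligible $\psi$ such that $s\psi$ agrees with a dyadic permutation on an open set of nearly full measure. Then $s\psi$ agrees on a slightly smaller set with an element of $\D$ close to $s$ in $\E$, and Step 4 applies.

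On a very small cube, rescaled to unit size, $s$ is $C^\infty$-close to its affine approximation. Cutting off a generating function of the discrepancy gives a negligible correction that makes $s$ affine on most of each cube.

The linear part is a product of transvections. In suitable linear symplectic coordinates, a transvection is $x\mapsto x+cy$. Take a periodic function $G$ with $G''=c$ on most of its period, and a cut-off $\chi$ equal to $1$ on most of a given open set. The time-one map of $\chi\,\delta^2G(y/\delta)$ is negligible as $\delta\to0$. On most of the open set it is locally affine, with the transvection as linear part. Finitely many such corrections make $s$ locally a translation on most of $Q$. A last negligible correction makes the translation vectors dyadic.
\end{proof}

\subsection{Thinning the support}

A compact subset of a finite union of submanifolds of codimension at least two has zero $p$-capacity for $p\le2$. That is, there are smooth functions $0\le\chi\le1$, equal to $1$ near the set, with arbitrarily small $W^{1,p}$-norm.

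Let $F$ generate $\{h_t\}$, and let $(1-\chi)F$ generate $\{h'_t\}$. Then $h_t^{-1}h'_t$ is generated by $-(\chi F_t)\circ h_t$, so $h'_1\to h_1$ in $d_p$. We call this \emph{cutting} along the set.

We also need a way to \emph{widen} a gap. Let $(u,v)$ be conjugate coordinates, and let $g(u)$ be smooth and non-decreasing with $|g|\le2$. Put $f_t(u)=u+tg(u)$ and $G_t=g\circ f_t^{-1}$. The Hamiltonian $vG_t(u)$ generates
\[
(u,v)\mapsto\big(f_t(u),\,v/f_t'(u)\big).
\]
Since $0\le G_t'\le1/t$ and $\int G_t'\le4$, we have $|G_t'|_p\le Ct^{1/p-1}$. So, after multiplication by a fixed cut-off, the flow up to time $\eta$ has length at most $C\eta^{1/p}$, \emph{uniformly in $g$}. The only term of the velocity that is not uniformly bounded contracts $v$. Hence the absolute value of each coordinate grows by at most $C\eta$.

\begin{lma}\label{thin}
Given $h\in\G$ and $\tau>0$, there are $\beta,\gamma>0$ with the following property. For every open $W\subset Q$ of measure greater than $1-\beta$ and all small enough $r$, there exist
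\begin{itemize}
\item finitely many disjoint open cubes of side $(1+\gamma)r$ in $W$, each containing a concentric closed cube of side at most $r$, the union of the closed cubes being denoted by $Y$;
\item a finite union $A$ of disjoint smooth arcs, each meeting $Y$ exactly in two end segments,
\end{itemize}
such that for every neighborhood $U$ of $A$ some $h'\in\G$ supported in $Y\cup U$ has $d_p(h,h')<\tau$.
\end{lma}

It is essential that $Y$ and $A$ are fixed before $U$.

\begin{proof}
We obtain $h'$ by cutting $h$ and then conjugating. As $\G$ is a topological group, it suffices to keep the norm of the conjugating map below a threshold that depends only on $h$ and $\tau$. Write $X$ for the current support.

\emph{Step 1: faces.} Fix $r$, and cut along the codimension-two skeleton of the grid of mesh $r$. Then, for some $m>0$, no point of $X$ has two coordinates within $4m$ of $r\Z$.

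At the center of each face of the grid near $X$, use coordinates $(x,y,z)$, where $x$ is normal to the face, $y$ is conjugate to $x$, and $z\in\R^{2n-2}$ carries the maximum norm. The sets
\[
V=\{|x|<m,\ \ |y|,|z|<r/2-m\}
\]
are disjoint. They contain all points of $X$ at distance less than $m$ from the faces, and $|y|,|z|\le r/2-4m$ on $X\cap V$. We find $\eta>0$ such that, for every $\eps>0$, a further cut and a short flow in the sets $V$ achieve
\begin{equation}\label{neck}
X\cap V\cap\{|x|\le\eta/4\}\subset\{|y|,|z|\le\eps\}.
\end{equation}
The parameters are chosen in the order $\eta,\eps,L,\delta,\xi$.

Cut along the planes $\{x=0,\ z_j\in\delta(\Z+\frac12)\}$. For small $\xi$, the $z$-projection of $X\cap V\cap\{|x|\le\xi\}$ then lies in disjoint closed cubes $Z_k$, of side less than $\delta$, centered at the points $\delta k$, $k\in\Z^{2n-2}$. We perform four moves. The first two are widenings with a cut-off $\zeta(x)\chi(y,z)$ supported in $V$, where $\zeta=1$ for $|x|\le m/2$ and $\chi=1$ for $|y|,|z|\le r/2-2m$. For small $\eta$, the set $X\cap V$ stays where $\chi=1$.

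(i) \emph{Separate.} Widen each coordinate $z_j$ for time $\eta$, with $g=\delta k_j$ on the projection of $Z_k$. This preserves $x$ on $X$. For $|x|\le\xi$ it translates $Z_k$ to a cube $Z_k'$ centered at $w_k=(1+\eta)\delta k$. These cubes are at least $\eta\delta$ apart.

(ii) \emph{Stretch.} Widen $x$ for time $\eta$, with $g(x)=x/\xi$ for $|x|\le\xi$. If $\xi<\eta\delta$, then $X\cap V\cap\{|x|\le\eta\}$ now lies in the ribbons $\{|y|\le\delta,\ z\in Z'_k\}$.

The total length of (i) and (ii) is $O(\eta^{1/p})$, uniformly in $\delta$ and $\xi$. This fixes $\eta$.

(iii) \emph{Stack.} Number the residue classes of $k$ modulo a large integer $L$ by integers $c(k)\in[1,L^{2n-2}]$. Let $\chi_k$ be cut-offs of the $Z_k'$ with disjoint supports and gradient $O(1/\eta\delta)$. Let $\zeta_1$ be supported in $|x|<\eta$, with $\zeta_1(x)=x$ for $|x|\le\eta/2$. Use the Hamiltonian
\[
-\delta L\,\zeta_1(x)\sum_kc(k)\chi_k(z),
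\]
cut off where $|y|$ exceeds a large multiple of $\delta$. On $X$ it preserves $x$ and $z$. For $|x|\le\eta/2$ it raises the $k$-th ribbon by $\delta Lc(k)$ in $y$.

(iv) \emph{Gather.} Let $0\le\zeta_2\le1-\eps$ be supported in $|x|<\eta/2$ and equal to $1-\eps$ for $|x|\le\eta/4$. The Hamiltonian $H_k=-\zeta_2(x)\,\om(w_k,z)$ preserves $x$ and sends $z$ to $z-t\zeta_2(x)w_k$. The factor $\om(w_k,z)$ is conserved and is $O(\delta)$ on the $k$-th ribbon, so $y$ changes there by $O(\delta)$, uniformly in $L$.

For given $x$ and $t$, consider the balls of radius $\eps L\delta/3$ in $(y,z)$ with centers
\[
\big(\delta Lc(k),\ (1-t\zeta_2(x))\,w_k\big).
\]
They are disjoint, since different residue classes are separated in $y$ and equal ones in $z$. Cut off $H_k$ in its ball, leaving it unchanged on the ball of half the radius, and sum over $k$. For large $L$, each ribbon stays in its smaller ball. For small $\delta$, the time-one map achieves \eqref{neck}.

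In (iii) and (iv) the gradients are bounded independently of $\delta$, and the supports lie in $|y|=O(\delta)$. So their lengths tend to zero with $\delta$.

Let $Y$ consist of the grid cubes near the support of $h$, shrunk by $\eta/4$ on every side. Let $A$ consist of the segments $\{|x|\le\eta/2,\ y=z=0\}$. By \eqref{neck}, $X$ lies in the union of $Y$ and an arbitrarily thin neighborhood of $A$. It remains to move $Y$ into $W$, by maps independent of $\eps$.

\emph{Step 2: making room.} Widen each coordinate of $Q$ for time $\gamma$, with $g$ equal on each shrunken grid interval to its midpoint, and with a cut-off depending only on $h$. This translates the cubes of $Y$ to the centers of the cells of a grid of mesh $(1+\gamma)r$. The length is $O(\gamma^{1/p})$, uniformly in $r$ and $\eta$. This fixes $\gamma$.

\emph{Step 3: entering $W$.} The cells of this grid lying in $Q$ form an array. Call a cell bad if it is not contained in $W$. For small $r$, the proportion of bad cells is less than $\theta^{2n}$, where $\theta=(2\beta)^{1/2n}$.

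Discard the layers in the first coordinate whose bad proportion is at least $\theta^{2n-1}$. They make up a proportion less than $\theta$. Send the $i$-th layer to the $i$-th remaining layer. Within each of these, repeat with the second coordinate and the threshold $\theta^{2n-2}$, and so on. For small $\beta$, every occupied cell is assigned a good cell at distance $O(\theta)$.

Move all occupied cells simultaneously along straight lines to their targets. Any two keep their order in the first coordinate in which they differ, so they never overlap. Linear Hamiltonians vanishing at the moving centers, cut off in the moving cells, carry $Y$ along with velocity $O(\theta/\gamma)$. This fixes $\beta$.
\end{proof}

\subsection{Estimating commutators}

\begin{proof}[Proof of Lemma \ref{comm}]
Fix $s$ and $\eps>0$. Choose $\tau<\eps$ so that $d_p(h,h')<\tau$ implies $d_p(shs^{-1},sh's^{-1})<\eps$. Take $\beta,\gamma$ from Lemma \ref{thin}. There is $\psi$ with $\|\psi\|_p\le\nu(s)+\eps$ such that $\theta=\psi^{-1}s$ is the identity, with zero action, on an open set $W$ of measure greater than $1-\beta$. Take $Y$ and $A$ for this $W$ and a small $r$.

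Lift $D\theta$ to the universal cover of $Sp(2n)$. On each cube of $Y$ the lift is an element of $\pi_1Sp(2n)=\Z$, bounded independently of $r$. We remove these integers as follows. Choose a smooth disc between the first squares of the closed cube and of its enlargement, and rotate it the required number of full turns. Add a constant to the Hamiltonian to make the action zero, and cut off in the enlarged cube. By scaling, the resulting map $R$ has norm $O(r)$, which we take to be less than $\eps$. Now $R^{-1}\theta$ is the identity near $Y$, with zero action and trivial lifted differential.

By Lemma \ref{arcs} in Appendix \ref{App:arcs}, there is a Hamiltonian $F$, vanishing near $Y$, whose flow $f_t$ satisfies $f_1=R^{-1}\theta$ near $A$. Choose $\chi$ equal to $1$ near $A$, with small $W^{1,p}$-norm. The time-one map $f'$ of $(\chi\circ f_t^{-1})F_t$ has norm less than $\eps$. It agrees with $R^{-1}\theta$ on $Y$ and on a neighborhood $U$ of $A$.

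Thus $s'=\psi Rf'$ agrees with $s$ on $Y\cup U$, and $\|s'\|_p\le\nu(s)+3\eps$. Take $h'$ from Lemma \ref{thin} for this $U$. Then $sh's^{-1}=s'h's'^{-1}$, so
\[
d_p(shs^{-1},h)\le\eps+d_p(s'h's'^{-1},h).
\]
Conjugation is jointly continuous at $(\id,h)$, and $\nu(s)\to0$ by Lemma \ref{nu}. The lemma follows.
\end{proof}

\section{Exact manifolds and quasi-isometries with $L^p$}\label{Sec:exact}

\begin{proof}[Proof of Corollary \ref{Hilbert}]
We have $a_{\phi\psi^{-1}}=(a_\phi-a_\psi)\circ\psi^{-1}$, so we may take $\psi=\id$. The lower bound is \eqref{ER}.

As $M$ is simply connected, there is a shortcut with $\len\gamma_x\le C$. By exactness, $b=a_\phi-\lambda(\gamma_x)$. Spheres span $H_2(M;\R)$ and have zero symplectic area. Attaching suitable spheres to $u_x$ on sets of suitable measure, we make all $\kappa_j$ vanish without changing $b$. Theorem \ref{main} gives the upper bound.

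By Theorem \ref{local}, the closure of $\G$ in $\E(M)$ contains all local elements. It therefore contains all shifts and all permutations of cells, so it equals $\E(M)$. In particular the actions are dense in $L^p(M)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{consequences}]
1. The infinite binary tree has no bi-Lipschitz embedding in a uniformly convex space \cite{Bo}. A quasi-isometric embedding of a free group would give one, after restriction to a sufficiently sparse subtree.

2. Quasi-isometric Banach spaces have the same Rademacher type, by Ribe's theorem (see \cite[Chapter 10]{BL}). The best type of $L^p$ is $p$.

3. Let $\Cal(\phi)=0$. For ergodic $T$, the coboundaries $b\circ T-b$ are dense among functions of zero mean, and they are actions of commutators in $\E(M)$. As $\G$ is dense in $\E(M)$, some commutator in $\G$ has action within $1$ of $a_\phi$. So $\phi$ is at distance at most $C$ from a commutator. The quasimorphism is therefore bounded, and hence zero, on $\ker\Cal$. It descends to a locally bounded homomorphism on $\R$, which is linear.

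4. The mean ergodic theorem gives $a_{\phi^k}/k\to\bar a_\phi$ in $L^p$.
\end{proof}

\begin{rmk}
Without their length bounds, the constructions in Lemma \ref{nu} show that $\G$ is dense in $\E(M)$ for every finite $p>1$. So Corollary \ref{Hilbert}, for any such $p$, would imply statement 3. The Hamiltonian group of the ball has infinitely many independent Hofer-Lipschitz homogeneous quasimorphisms \cite{BEP}, and for $p>2n$ they are $L^p$-Lipschitz by the Sobolev inequality. Hence Corollary \ref{Hilbert} fails for $p>2n$.
\end{rmk}

\appendix

\section{Isotopies of arcs}\label{App:arcs}

The next lemma is an instance of the $h$-principle for subcritical isotropic embeddings (cf.\ \cite{EM}). We give a direct proof.

\begin{lma}\label{arcs}
Let $Y,A\subset Q$ be as in Lemma \ref{thin}. Let $\theta\in\G$ be the identity near $Y$, with zero action there. Suppose that $D\theta$ is a contractible loop in $Sp(2n)$ along each arc. Then $\theta$ agrees near $A$ with the time-one map of a Hamiltonian compactly supported in $Q\setminus Y$.
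\end{lma}

\begin{proof}
The set $Q\setminus Y$ is simply connected, and $2n\ge4$. By general position there is an isotopy of embeddings $\alpha_t$ from the inclusion of $A$ to $\theta|_A$, stationary near $Y$ and otherwise avoiding $Y$. The action vanishes at the endpoints, so $\lambda(\alpha_1)=\lambda(\alpha_0)$ for each arc.

We first make $\lambda(\alpha_t)$ constant. Take a short stationary subarc outside $Y$ which the rest of the isotopy avoids, and Darboux coordinates in which it is the $x_1$-axis. Replace it by
\[
x_2=\rho(x_1)\cos Nx_1,\qquad y_2=c(t)\,\rho(x_1)\sin Nx_1 ,
\]
where $\rho$ is a small bump function. This changes $\lambda(\alpha_t)$ by $c(t)\big(\frac N2\int\rho^2+O(1)\big)$. For large $N$, a small $c(t)$ gives the required correction. We create the wave before the isotopy and remove it afterwards, with $c=0$.

Next, use the fibration $Sp(2n)\to\R^{2n}\setminus0$ to cover the motion of the tangent vectors by symplectic matrices, equal to the identity at $t=0$ and near $Y$. At $t=1$ they differ from $D\theta$ by a loop in the fiber which is contractible in $Sp(2n)$. As $\pi_2(\R^{2n}\setminus0)=0$, this loop is contractible in the fiber. So we may arrange that the matrices end at $D\theta$.

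Choose germs of embeddings along $A$ with these $1$-jets, equal to the identity near $Y$ and at $t=0$, and equal to $\theta$ at $t=1$. Moser's argument in a tubular neighborhood makes them symplectic and preserves these conditions. Near each moving arc, this isotopy is generated by a function that vanishes near the first end segment. Near the second end segment the function is the constant $\frac d{dt}\lambda(\alpha_t)=0$. Cut it off.
\end{proof}

\section{Homotopy invariance of the cost}\label{App:homotopy}

Let $\phi_{s,t}$ be a homotopy of Hamiltonian paths with fixed endpoints. Let $X=X_H$ and $Y=X_F$ generate it in the $t$- and $s$-directions. If $M$ is closed, take $F$ of zero mean and the mean of $H$ independent of $s$. Then $F=0$ for $t=0,1$, and
\[
\partial_sH-\partial_tF=dF(X)=-dH(Y)=\om(Y,X).
\]
Keep $\gamma_x$ fixed, and extend $u_x$ by the trace of $\phi_{s,t}(x)$. For a closed form $\sigma$ we have $\frac d{ds}\sigma(u_x)=\int_0^1\sigma(Y,X)\,dt$. The displayed identity gives $\frac d{ds}\int_0^1H(\phi_{s,t}x)\,dt=\int_0^1\om(X,Y)\,dt$. Hence $b$ does not change.

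Applying \eqref{stokes} to $\iota_Y\sigma$ and integrating by parts, we get
\[
\int_0^1\!\!\int\sigma(Y,X)\,d\mu\,dt=-\int_0^1\!\!\int dH(Y)\tr\sigma\,d\mu\,dt=\frac d{ds}\int_0^1\!\!\int H\tr\sigma\,d\mu\,dt .
\]
So the $\kappa_j$ do not change either.

\end{document}
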